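\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Mom}{\mathcal{M}}
\newcommand{\Ray}{\mathcal{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}

\title{The Benjamin-Ono Initial-Value Problem for Random Data:\\
Complex Time and Relaxation in Infinite Volume}
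\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine long-time limits for the Benjamin-Ono equation on $\R$ with
spatially homogeneous random initial data of arbitrary size. For every
$p\ge1$, the time average of the expected value of
$(\Pi u)^p\overline{\Pi u}$ converges, at a polynomial rate, to an explicit
functional of the density of states of the Lax operator. These moments are
not conserved for $p\ge2$. In particular, the skewness and the kinetic
energy relax in time average, and the limiting skewness is strictly
positive. The same rate holds on a circle, independently of its length. The
proof rests on a property of rational solutions: the moments are bounded
holomorphic functions of time in a half-plane, and the distance to their
limits is controlled by the scaling-critical norm $\dot H^{-1/2}$.
\end{abstract}

\noindent\textbf{Key words.} Benjamin-Ono equation, random initial data,
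integrable turbulence, density of states

\smallskip
\noindent\textbf{AMS subject classifications.} 35Q51, 37K10, 35B40, 35R60

\section{Introduction}
Long internal waves in a deep stratified fluid are modeled \cite{Benjamin}
by the Benjamin-Ono equation
\begin{equation}\label{eq:BO}
\partial_tu+\partial_x(u^2)=\partial_x|D|u,\qquad D=-\ii\partial_x,
\end{equation}
for a real-valued function $u(t,x)$. For data that decay at infinity, its
long-time behavior is now well understood. G\'erard \cite{Gerard} found an
explicit formula for the solution. Blackstone, Gassot, G\'erard, and Miller
\cite{BGGM} reduced it to finite determinants for rational data and deduced
scattering in an example. Gassot, G\'erard, and Miller \cite{GGM} then
proved soliton resolution; see \cite{PanTian,IST} for further developments.
In all these results the waves eventually move apart.

A wave field that fills the whole line behaves differently, because its
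components never stop interacting. This is the regime that Zakharov
\cite{Zakharov} named \emph{integrable turbulence}. The expectation is that
the statistics of the field settle down to values that depend on the initial
law only through the density of states of the Lax operator. A conserved
density cannot detect such a process. The test is a quantity that does
evolve, the simplest one for \eqref{eq:BO} being the skewness. In this paper
we prove that relaxation takes place, in time average, for an infinite
family of such quantities, and we compute the limits. The volume is infinite
from the start, and no smallness or nonresonance condition is imposed.

\begin{definition}[Random data]\label{def:data}
Let $\xi_j$, $j\in\Z$, be independent, identically distributed, real-valued
random functions supported in a fixed bounded interval. Assume that there
are constants $B_m$ such that $\|\xi_j\|_{C^m}\le B_m$ almost surely for all
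$m\ge0$. Set
\[
U_0(x):=\sum_{j\in\Z}\xi_j(x-j),\qquad u_0:=U_0'.
\]
For an integer $\ell\ge1$, define $\ell$-periodic functions $U_0^\ell$ and
$u_0^\ell$ in the same way, with the index of $\xi_j$ reduced modulo $\ell$
to $(-\ell/2,\ell/2]$. For a random field $F$, write
$\av{F}:=\E\int_0^1F(x)\dd x$.
\end{definition}

We denote the corresponding solutions of \eqref{eq:BO} by $u$ and $u^\ell$.
The solution $u$ is global by a theorem of Wang \cite{Wang}, recalled in
Section~\ref{sec:long-time}. Let $\Pi$ be the Szeg\H{o} projection onto
nonnegative frequencies. It is also shown in Section~\ref{sec:long-time}
that $\Pi u(t)$ is a well-defined random field with $u=2\operatorname{Re}\Pi
u$ and with finite moments of all orders.

On the circle of length $\ell$ we put $h:=2\pi/\ell$, and we write
$\langle f\rangle$ for the mean value of $f$. The Lax operator of a smooth
real function $u$ of mean zero is $L_u:=D-T_u$, where $T_ug:=\Pi(ug)$. It
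acts on the Hardy space $L^2_+$. Its eigenvalues $\lambda_0<\lambda_1<\cdots$
are conserved by \eqref{eq:BO}, and the numbers
\[
s_n:=nh-\lambda_n
\]
form a nonincreasing sequence tending to zero \cite{GK}. For $p\ge1$ we
compare
\begin{equation}\label{eq:MI}
\Mom_p(u):=\big\langle(\Pi u)^p\,\overline{\Pi u}\big\rangle
\qquad\text{with}\qquad I_p(u):=h\sum_{n\ge0}s_n^p .
\end{equation}
Finally, let $\sigma_\ell(k):=s_n(u_0^\ell)$ for $nh\le k<(n+1)h$.

\begin{theorem}[Relaxation on the line]\label{thm:line}
As $\ell\to\infty$, $\sigma_\ell$ converges in probability in
$L^1(0,\infty)$ to a deterministic, bounded, nonincreasing, rapidly decaying
function $\sigma\ge0$. For every integer $p\ge1$ there is a constant $C_p$
such that, for all $T\ge1$,
\begin{equation}\label{eq:main}
\left|\frac1T\int_0^T\av{(\Pi u(t))^p\,\overline{\Pi u(t)}}\dd t
-\int_0^\infty\sigma(k)^p\dd k\right|\le C_pT^{-1/16}.
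\end{equation}
\end{theorem}

The integrated density of states
$\mathcal N(\lambda):=\lim_{\ell\to\infty}h\,\#\{n:\lambda_n\le\lambda\}$ is
the inverse function of $k\mapsto k-\sigma(k)$. The limit in \eqref{eq:main}
is therefore
\[
\int_0^\infty\sigma(k)^p\dd k
=\int_\R(\mathcal N(\lambda)-\lambda)^p\dd\mathcal N(\lambda).
\]

\begin{corollary}[Skewness and kinetic energy]\label{cor:skew}
Up to errors $O(T^{-1/16})$,
\begin{align*}
\frac1T\int_0^T\av{u^3}\dd t&=6\int_0^\infty\sigma^2\dd k,\\
\frac1T\int_0^T\av{u|D|u}\dd t
&=\av{u_0|D|u_0-\tfrac23u_0^3}+4\int_0^\infty\sigma^2\dd k .
\end{align*}
The first limit is strictly positive unless $u_0=0$ almost surely.
\end{corollary}

\begin{proof}
The identities $\av{(\Pi u)^3}=0$ and
$\av{\frac12u|D|u-\frac13u^3}=\mathrm{const}$ hold for $u^\ell$, and they
pass to the limit by Lemma~\ref{lem:limit} below. The first one gives
$\av{u^3}=6\operatorname{Re}\av{(\Pi u)^2\overline{\Pi u}}$. Both formul\ae\
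now follow from the case $p=2$ of \eqref{eq:main}. The case $p=1$ gives
$\av{u_0^2}=2\int\sigma\dd k$, so $\sigma$ vanishes only if $u_0$ does.
\end{proof}

\begin{remark}[What the field remembers]
If $\xi_j$ and $-\xi_j$ have the same law, the third moment is initially
zero, and it would stay zero under the linearized flow. By
Corollary~\ref{cor:skew}, the nonlinear flow creates a permanent asymmetry,
so the field does not become Gaussian. Moreover, the limits in
\eqref{eq:main} determine $\sigma$. Thus the whole density of states can be
read off from the time-averaged statistics of $\Pi u$ at a single point.
\end{remark}

\begin{remark}[What is not proved]
We do not prove that the full law of $u(t)$ converges; for instance, we do
not identify the limit of $\av{|\Pi u|^4}$. We also use that $u_0$ has a
bounded primitive, and the exponent $1/16$ is not meant to be sharp. The
average in time is natural in this generality. Indeed,
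Definition~\ref{def:data} includes every smooth deterministic $1$-periodic
datum of mean zero, and for these the moments are almost periodic in $t$.
\end{remark}

Theorem~\ref{thm:line} is deduced from an estimate on circles, which
concerns individual realizations and is uniform in the period.

\begin{theorem}[A relaxation time independent of the volume]\label{thm:circle}
For every integer $p\ge1$ there is a constant $C_p$ such that, for all
$\ell\ge1$ and $T\ge1$,
\[
\E\left|\frac1T\int_0^T\Mom_p(u^\ell(t))\dd t-I_p(u_0^\ell)\right|
\le C_pT^{-1/16}.
\]
\end{theorem}

The mechanism behind these results is deterministic, and it is visible on
rational data. Let $z=\ee^{\ii hx}$. For $N\ge1$, let $\G_N$ be the set of
real functions of mean zero such that
\begin{equation}\label{eq:rational}
\Pi u=-\frac{DQ}{Q},\qquad Q=\prod_{j=1}^N(1-q_jz),\qquad |q_j|<1 .
\end{equation}
This set is invariant under the flow. For $u\in\G_N$, let $P_u$ be the
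orthogonal projection onto the span $\K_u$ of the first $N+1$ eigenfunctions
of $L_u$. Let $A_u$ be the restriction of $P_uT_{\Pi u}$ to $\K_u$. We shall
see that $h\tr A_u^p=\Mom_p(u)$. We also need the critical norm per unit
length,
\[
H(u):=\sum_{k\ge1}\frac{|\widehat u_k|^2}{hk},\qquad
\widehat u_k:=\langle u\,\ee^{-\ii khx}\rangle,
\]
and its Poisson integral in time,
\[
\widetilde H(\tau-\ii\theta):=\frac1\pi\int_\R
\frac{\theta\,H(u(t))}{(t-\tau)^2+\theta^2}\dd t,\qquad\theta>0 .
\]

\begin{theorem}[Rational solutions in complex time]\label{thm:complex}
Let $u(t)\in\G_N$ be a solution of \eqref{eq:BO}, and let $b:=Nh+s_0$. Let
$\mathsf w$ be a word of length $r\ge1$ in two noncommuting letters. Then
\[
G(t):=h\tr_{\K_{u(t)}}\mathsf w(L_{u(t)},A_{u(t)})
\]
extends to a bounded holomorphic function on $\operatorname{Im}t<0$,
continuous up to the real axis, and
\begin{equation}\label{eq:complex}
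\left|G(t)-h\sum_{n=0}^N\mathsf w(\lambda_n,s_n)\right|
\le C_r\,b^{\,r+1/4}
\left(\frac{\widetilde H(t)}{|\operatorname{Im}t|}\right)^{1/4}.
\end{equation}
The constant $C_r$ depends only on $r$.
\end{theorem}

In other words, on time average the noncommuting pair $(L_u,A_u)$ behaves
like a commuting pair with joint spectrum $\{(\lambda_n,s_n)\}$. This happens
as soon as the critical norm has grown more slowly than $t$. Randomness is
used only to check that last condition.

\begin{remark}[Recent related literature]
For the focusing nonlinear Schr\"odinger equation, formul\ae\ for long-time
moments in terms of the density of states are derived in
\cite{CongyEtAl,CongyEl}, under the hypothesis that the field becomes a
soliton gas. For \eqref{eq:BO}, invariant measures on a fixed circle are
constructed in \cite{TV}, and random data on large circles are studied from
the viewpoint of wave kinetic theory in \cite{Kinetic}. On a fixed circle,
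time averages exist by almost periodicity \cite{GK}, but this gives no
information when the period is sent to infinity first. For bounded data on
the line, \cite{Wang} provides the flow and polynomial bounds, and shows that
quasi-periodic orbits can fail to be precompact. We know of no earlier result
that identifies the long-time limit of a nonconserved observable for
\eqref{eq:BO} with homogeneous random data on $\R$.
\end{remark}

\begin{remark}[Origin of the method]
The quantity $I_2$ appears in the formula of \cite{GK} for the Hamiltonian in
terms of the actions. For averages over a whole invariant torus, the case
$p=2$ is a virial identity. The one-sided time spectrum in
Theorem~\ref{thm:complex} is a classical counterpart of the triangularity of
the Jack polynomials \cite{Macdonald}, which diagonalize the quantum
Benjamin-Ono equation \cite{NS}. In imaginary time, the flow sorts a flag of
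subspaces, as in the QR algorithm and the Toda flow \cite{DNT}.
Lemma~\ref{lem:hautus} uses the controllability test of Hautus \cite{Hautus}.
Testing $L_u$ on Szeg\H{o} kernels, as we do in Lemmas~\ref{lem:bounds} and
\ref{lem:stability}, is also the starting point of \cite{Wang}.
\end{remark}

Section~\ref{sec:formula} recalls the solution formula and applies it to
rational data. In Section~\ref{sec:flag} we continue the resulting
finite-dimensional problem to complex time, and in Section~\ref{sec:complex}
we prove Theorem~\ref{thm:complex}. Section~\ref{sec:approx} approximates
general data by rational ones, uniformly in the period.
Section~\ref{sec:critical} bounds the critical norm for random data.
Theorems~\ref{thm:circle} and \ref{thm:line} are proved in
Section~\ref{sec:long-time}. No constant in this paper depends on $\ell$.

\section{The solution formula and rational data}\label{sec:formula}

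We use the inner product $\langle f|g\rangle:=\langle f\bar g\rangle$, the
orthonormal basis $e_j:=z^j$, $j\ge0$, of $L^2_+$, and the shift $Sg:=zg$.
Lebesgue norms on the circle are taken with respect to $\mathrm dx/\ell$. Let
$f_n$ be normalized eigenfunctions of $L_u$, and let
$\Ray(g):=\langle L_ug|g\rangle/\|g\|^2$.

The following facts are from \cite{GK}, rescaled to period $\ell$. One has
$S^*L_uS=L_u+h$, so that
\begin{equation}\label{eq:shift}
\Ray(Sg)=\Ray(g)+h .
\end{equation}
The gaps $\gamma_n:=\lambda_n-\lambda_{n-1}-h$ are nonnegative. The set
$\G_N$ consists of the potentials with $\gamma_n=0$ for all $n>N$. Its subset
$\{\deg Q=N\}=\{\gamma_N>0\}$ carries Birkhoff coordinates in
$\mathbb C^{N-1}\times\mathbb C^*$ whose squared moduli are proportional to
the gaps. In particular, the potentials with $\gamma_1,\dots,\gamma_N>0$ are
dense in $\G_N$.

We use the solution formula in the operator form established in
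\cite[Section 2]{Gerard}; see also \cite[Lemma 2.1]{Wang}. For a smooth
periodic solution there are unitary operators $\Omega_t$ on $L^2_+$ such that
\begin{equation}\label{eq:Gerard}
\Omega_t1=1,\qquad\Omega_t^*L_{u(t)}\Omega_t=L_{u(0)},\qquad
\Omega_t^*S\Omega_t=\ee^{-\ii h^2t}S\,\ee^{-2\ii htL_{u(0)}} .
\end{equation}

For $u\in\G_N$, introduce the Blaschke product and the compressed shift
\[
\Theta:=\prod_{j=1}^N\frac{z-\bar q_j}{1-q_jz}=\ee^{\ii\varphi},\qquad
M_u:=P_uS|_{\K_u}.
\]
By \eqref{eq:rational},
\begin{equation}\label{eq:phase}
\varphi'=h\sum_{j=1}^N\frac{1-|q_j|^2}{|1-q_jz|^2}=Nh+u .
\end{equation}

\begin{lemma}\label{lem:model}
Let $u\in\G_N$, and drop the subscript $u$.
\begin{enumerate}
\item[(i)] We have $\lambda_N=Nh$ and
$\K=(z\Theta L^2_+)^\perp=\spn\{e_j/Q:0\le j\le N\}$. In particular,
$1\in\K$ and $\K^\perp$ is invariant under $S$.
\item[(ii)] For bounded $F$, $h\tr(PT_FP)=\langle F\,(u+Nh+h)\rangle$. In
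particular, $h\tr A^p=\Mom_p(u)$ and $h\tr M^k=\overline{\widehat u_k}$ for
$p,k\ge1$.
\item[(iii)] The operator $A$ commutes with $M$, $A1=-L1$, and
\[
(L+A)Pe_j-jh\,Pe_j\in\spn\{Pe_i:i<j\}.
\]
\item[(iv)] $\det\big(\langle Pe_i|Pe_j\rangle\big)_{0\le i,j\le N}
=\ee^{-H(u)/h}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:phase}, $u\Theta=D\Theta-Nh\Theta\in L^2_+$. Hence
$L(\Theta e_j)=(N+j)h\,\Theta e_j$ for $j\ge0$. Eigenvalues are at least $h$
apart, so all the others are below $Nh$. Since $z\Theta L^2_+$ has
codimension $N+1$, this proves (i).

The reproducing kernel of $(z\Theta L^2_+)^\perp$ takes the value
$(\varphi'+h)/h$ on the diagonal, which gives the trace formula in (ii).
Because $\K^\perp$ is invariant, the map $F\mapsto PT_F|_\K$ is
multiplicative on bounded analytic functions. This gives the rest of (ii) and
the commutation in (iii). Next, $L1=-\Pi u\in\K$, so $A1=-L1$. The last claim
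of (iii) follows by projecting $L+T_{\Pi u}=D-T_{\overline{\Pi u}}$, which is
triangular in the basis $(e_j)$ and preserves $\K^\perp$.

For (iv), the matrix $\langle Pe_i|e_j/Q\rangle=\langle e_i|e_j/Q\rangle$ is
unitriangular. The determinant is therefore the reciprocal of the Gram
determinant of $(e_j/Q)_{0\le j\le N}$, that is, of the Toeplitz determinant
of order $N+1$ with symbol $|Q|^{-2}$. For this Bernstein-Szeg\H{o} weight,
the Toeplitz determinants of order at least $N$ all equal the strong
Szeg\H{o} limit $\exp\sum_{k\ge1}k|c_k|^2$, where $c_k$ are the Fourier
coefficients of $-\log|Q|^2$; see \cite{Simon}. Here
$c_k=\widehat u_k/(hk)$.
\end{proof}

For an operator $X$ on $\K$, let $\|X\|_{(q)}:=(h\tr|X|^q)^{1/q}$.

\begin{lemma}\label{lem:bounds}
Let $u\in\G_N$ and $b=Nh+s_0$. For $j\ge1$ and $2\le q<\infty$,
\[
\|u\|_\infty\le8b,\qquad\|\partial_x^j\Pi u\|_\infty\le C_jb^{j+1},\qquad
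\|\Pi u\|_{L^q}\le C_qb,\qquad\|A_u\|_{(q)}\le C_qb^{1+1/q}.
\]
\end{lemma}

\begin{proof}
For $|\zeta|<1$, let $k_\zeta:=(1-|\zeta|^2)^{1/2}(1-\bar\zeta z)^{-1}$, and
let $F[\zeta]$ denote the harmonic extension of $F$. Then
\begin{equation}\label{eq:kernel}
\langle L_uk_\zeta|k_\zeta\rangle=\frac{h|\zeta|^2}{1-|\zeta|^2}-u[\zeta].
\end{equation}
The left-hand side is at least $-s_0$, so
\[
\varphi'[\zeta]=h\sum_{j=1}^N\frac{1-|q_j\zeta|^2}{|1-q_j\zeta|^2}
\le b+\frac{h|\zeta|^2}{1-|\zeta|^2}.
\]
Taking $\zeta=\bar q_j$ and keeping one term gives $1-|q_j|^2\ge h/b$. Define
$\rho\in[0,1)$ by $1-\rho^2=h/b$. Then $|q_j|\le\rho$, and hence
$|1-\rho q_jz|\le2|1-q_jz|$ for $|z|=1$. Therefore
$0<\varphi'\le4\varphi'[\rho z]\le8b$, which is the first bound.

For the second, differentiate $\Pi u=h\sum_iq_iz/(1-q_iz)$. Since
$h\le2b|1-q_iz|$ and $h\le b(1-|q_i|^2)$,
\[
|\partial_x^j\Pi u|\le C_j\sum_i\frac{h^{j+1}}{|1-q_iz|^{j+1}}
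\le C_j'\,b^j\varphi' .
\]
The third bound is the theorem of M.~Riesz. Finally,
$A^*A\le PT_{|\Pi u|^2}P$. Jensen's inequality and Lemma~\ref{lem:model}(ii)
then give $h\tr|A|^q\le\langle|\Pi u|^q(\varphi'+h)\rangle\le C_qb^{q+1}$.
\end{proof}

\section{The Fourier flag in complex time}\label{sec:flag}

Throughout this section, $u(0)\in\G_N$ satisfies
$\gamma_1,\dots,\gamma_N>0$. We write $\K$, $L$, and $M$ for the space and
the operators on it associated with $u(0)$. For $t=\tau-\ii\theta$ with
$\theta\ge0$, put
\[
E:=\ee^{-2\ii htL},\qquad w_j:=(EM)^jE1,\qquad
W_k:=\spn\{w_0,\dots,w_{k-1}\}.
\]
For real $t$, the operator $V_t:=\Omega_tE^{-1}$ maps $\K$ unitarily onto
$\K_{u(t)}$, and by \eqref{eq:Gerard},
\begin{equation}\label{eq:V}
V_t^*L_{u(t)}V_t=L,\qquad V_t^*M_{u(t)}V_t=\ee^{-\ii h^2t}EM,\qquad
V_t^*P_{u(t)}e_j=\ee^{-\ii jh^2t}w_j .
\end{equation}
Thus $(W_k)$ is the flag of the first Fourier modes at time $t$, seen in a
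frame in which the Lax operator is fixed.

Let us first describe the idea. When $\theta>0$, each factor $E$ damps high
energies, and this pushes $W_k$ towards $\spn\{f_0,\dots,f_{k-1}\}$. Any
excess energy left in $W_k$ makes the determinant of $w_0,\dots,w_N$
exponentially small in $\theta$. But this determinant has no zeros in the
half-plane. Its modulus is therefore fixed by its boundary values, which are
given by Lemma~\ref{lem:model}(iv).

We work in the exterior powers $\bigwedge^k\K$. Let $L_k$ be the operator
induced by $L$ as a derivation. Its lowest eigenvalue
$\Lambda_k:=\lambda_0+\dots+\lambda_{k-1}$ is simple, with eigenvector
$\mathbf f_k:=f_0\wedge\dots\wedge f_{k-1}$. For a subspace $W$ of dimension
$k$, with orthogonal projection $P_W$, define the excess energy
\[
\mathcal E(W):=\tr(LP_W)-\Lambda_k\ge0 .
\]
It is the Rayleigh quotient of $L_k-\Lambda_k$ at the wedge product of any
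basis of $W$.

\begin{lemma}\label{lem:hautus}
\begin{enumerate}
\item[(i)] If $\theta\ge0$ and $Y$ is a unitary operator on $\K$ commuting
with $L$, then $1$ is a cyclic vector for $M\ee^{-2h\theta L}Y$.
\item[(ii)] $\langle1\wedge M^{\wedge k}\mathbf f_k|\mathbf f_{k+1}\rangle\ne0$
for $0\le k\le N$.
\item[(iii)] $\langle M^{\wedge k}\mathbf f_k|\mathbf f_k\rangle\ne0$ for
$1\le k\le N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $M^*=S^*|_\K$. If $w\ne0$ is orthogonal to $1$, then $w=SS^*w$, so
$\Ray(w)=\Ray(S^*w)+h$ by \eqref{eq:shift}.

If (i) fails, the orthogonal complement of the cyclic subspace contains an
eigenvector $w$ of the adjoint. Thus $w\perp1$, and $w$ is a nonzero multiple
of $Y^*\ee^{-2h\theta L}S^*w$. Applying $Y^*\ee^{-2h\theta L}$ does not
increase $\Ray$. Hence $\Ray(w)\le\Ray(S^*w)$, a contradiction.

If (ii) fails, some nonzero $w\in\spn\{f_0,\dots,f_k\}$ is orthogonal to
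$1,Mf_0,\dots,Mf_{k-1}$. Then $S^*w\perp f_0,\dots,f_{k-1}$, and we get
$\lambda_k\ge\Ray(w)\ge\lambda_k+h$.

If (iii) fails, some nonzero $g\in\spn\{f_0,\dots,f_{k-1}\}$ satisfies
$Sg\perp f_0,\dots,f_{k-1}$. Then $\lambda_k\le\Ray(Sg)\le\lambda_{k-1}+h$,
contrary to $\gamma_k>0$.
\end{proof}

\begin{proposition}[Energy of the flag]\label{prop:energy}
For $\theta\ge0$, the vectors $w_0,\dots,w_N$ form a basis of $\K$. As
$\theta\to\infty$, $W_k\to\spn\{f_0,\dots,f_{k-1}\}$ uniformly in $\tau$.
Moreover, for $\theta>0$,
\begin{equation}\label{eq:energy}
h^2\sum_{k=1}^N\mathcal E(W_k)\le\frac{\widetilde H(t)}{4\theta}.
\end{equation}
\end{proposition}

\begin{proof}
Since $w_j=E(ME)^j1$, the first claim follows from
Lemma~\ref{lem:hautus}(i). Define
\[
\omega_k:=\ee^{2\ii ht(\Lambda_1+\dots+\Lambda_k)}\,
w_0\wedge\dots\wedge w_{k-1},\qquad
E_k:=\ee^{-2\ii ht(L_k-\Lambda_k)} .
\]
With $\omega_0=1$, we have the recursion
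\begin{equation}\label{eq:recursion}
\omega_{k+1}=E_{k+1}\big(1\wedge M^{\wedge k}\omega_k\big).
\end{equation}
As $\theta\to\infty$, $E_k$ converges to the orthogonal projection onto
$\mathbf f_k$, uniformly in $\tau$. By Lemma~\ref{lem:hautus}(ii) and
induction, $\omega_k$ converges to a nonzero multiple of $\mathbf f_k$. This
is the second claim.

Write $\omega_{N+1}=\Delta(t)\mathbf f_{N+1}$. The function $\Delta$ is
entire, and $|\Delta|\le1$ for $\theta\ge0$ by \eqref{eq:recursion}. We have
just seen that $|\Delta|$ is bounded below for large $\theta$. It is also
bounded below on each strip $0\le\theta\le\theta_0$, by
Lemma~\ref{lem:hautus}(i) and the compactness of the set of operators $Y$.
So $\log|\Delta|$ is a bounded harmonic function in the lower half-plane. On
the real axis, $|\Delta|^2=\ee^{-H(u(t))/h}$ by \eqref{eq:V} and
Lemma~\ref{lem:model}(iv). Hence
\begin{equation}\label{eq:outer}
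-\log|\Delta(t)|^2=\widetilde H(t)/h .
\end{equation}

Now let $\omega':=1\wedge M^{\wedge k}\omega_k$, so that
$\|\omega'\|\le\|\omega_k\|$. The function
\[
\psi(s):=\log\big\|\ee^{-s(L_{k+1}-\Lambda_{k+1})/2}\omega'\big\|^2
\]
is convex, and $\psi'(4h\theta)=-\mathcal E(W_{k+1})$. Therefore
\[
\log\|\omega_{k+1}\|^2=\psi(4h\theta)\le\psi(0)+4h\theta\,\psi'(4h\theta)
\le\log\|\omega_k\|^2-4h\theta\,\mathcal E(W_{k+1}).
\]
Summing over $k$ and using \eqref{eq:outer} gives \eqref{eq:energy}.
\end{proof}

Since $E1$ is cyclic for $EM$, there is a unique operator $A(t)$ on $\K$ that
commutes with $EM$ and satisfies $A(t)E1=-LE1$. It is given by
$A(t)w_j=-(EM)^jLE1$. Thus $A(t)$ is meromorphic in $t\in\mathbb C$, with no
poles for $\operatorname{Im}t\le0$. By \eqref{eq:V} and
Lemma~\ref{lem:model}(iii),
\begin{equation}\label{eq:Areal}
A(t)=V_t^*A_{u(t)}V_t,\qquad t\in\R,
\end{equation}
and
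\begin{equation}\label{eq:triangular}
(L+A(t))w_j-jh\,w_j\in W_j,\qquad0\le j\le N .
\end{equation}
The relation \eqref{eq:triangular} holds first for real $t$, and then for
$\operatorname{Im}t\le0$ by analytic continuation.

\begin{proposition}\label{prop:bounded}
The function $A(t)$ is bounded on $\operatorname{Im}t\le0$. Consequently, it
is the Poisson integral of its boundary values, and
$\|A(t)\|_{(q)}\le C_qb^{1+1/q}$ for $2\le q<\infty$.
\end{proposition}

\begin{proof}
On strips, boundedness follows from the compactness argument used above. Let
$\theta\to\infty$ and $1\le k\le N$. The operator
$\ee^{2\ii ht\Lambda_k}(EM)^{\wedge k}=E_kM^{\wedge k}$ converges, uniformly
in $\tau$, to the rank-one operator
$\omega\mapsto\langle M^{\wedge k}\omega|\mathbf f_k\rangle\mathbf f_k$. This
limit has a nonzero eigenvalue by Lemma~\ref{lem:hautus}(iii). So for large
$\theta$, $(EM)^{\wedge k}$ has a simple dominant eigenvalue. This means that
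the $k$ largest eigenvalues of $EM$ are separated in modulus from the others.

Let $Z_k$ be the spectral subspace of $EM$ for those other eigenvalues, and
let $Z_0:=\K$. The subspace $Z_k$ is invariant under $A(t)$. The $k$-form
that defines it is the dominant left eigenvector of $(EM)^{\wedge k}$, so
\[
Z_k\longrightarrow\{g\in\K:Mg\perp f_0,\dots,f_{k-1}\}.
\]
By Lemma~\ref{lem:hautus}(iii) and Proposition~\ref{prop:energy}, this limit
is transversal to the limit of $W_k$. Hence unit vectors spanning the lines
$W_{k+1}\cap Z_k$, $0\le k\le N$, form a basis whose condition number stays
bounded as $\theta\to\infty$.

In this basis $A(t)$ is lower triangular. By \eqref{eq:triangular}, $L+A(t)$
is upper triangular with diagonal entries $kh$. So each entry of $A(t)$ is
either zero or determined by the corresponding entry of $L$, and $A(t)$ is
bounded. The last assertion follows from \eqref{eq:Areal},
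Lemma~\ref{lem:bounds}, and the convexity of the norm.
\end{proof}

\section{Derivation of the estimate \eqref{eq:complex}}\label{sec:complex}

\begin{proof}[Proof of Theorem~\ref{thm:complex}]
Assume first that $\gamma_1,\dots,\gamma_N>0$. By \eqref{eq:Areal},
$G(t)=h\tr\mathsf w(L,A(t))$ for real $t$. Proposition~\ref{prop:bounded}
provides the bounded holomorphic extension.

Fix $t$ with $\theta>0$, and set $\varepsilon:=h^2\sum_k\mathcal E(W_k)$. Let
$\pi_k$ be the orthogonal projection onto $W_{k+1}\ominus W_k$, and put
\[
J:=\sum_{k=0}^N\lambda_k\pi_k,\qquad R:=L-J .
\]
We claim that
\begin{equation}\label{eq:R}
\|R\|_{(2)}\le3b^{3/4}\varepsilon^{1/4}.
\end{equation}
For an integer $m\ge1$, let $\tilde\lambda_k$ be the average of
$\lambda_k,\dots,\lambda_{k-m+1}$, where $\lambda_j:=\lambda_0$ for $j<0$.
Let $\tilde J:=\sum_k\tilde\lambda_k\pi_k$. Summation by parts gives
\[
\tr(L-\tilde J)^2=\sum_{k=0}^N(\lambda_k-\tilde\lambda_k)^2
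+2\sum_{k=1}^N(\tilde\lambda_k-\tilde\lambda_{k-1})\,\mathcal E(W_k).
\]
Since $\lambda_N-\lambda_0=b$, we have
\[
0\le\tilde\lambda_k-\tilde\lambda_{k-1}\le\frac bm,\qquad
0\le\lambda_k-\tilde\lambda_k\le b,\qquad
\sum_k(\lambda_k-\tilde\lambda_k)\le(m-1)b .
\]
Thus $\|J-\tilde J\|_{(2)}^2\le(m-1)hb^2$ and
$\|L-\tilde J\|_{(2)}^2\le(m-1)hb^2+2b\varepsilon/(mh)$. Choosing $m$ with
$(m-1)h\le(\varepsilon/b)^{1/2}\le mh$ proves \eqref{eq:R}.

In an orthonormal basis adapted to the flag $(W_k)$, $J$ is diagonal. By
\eqref{eq:triangular}, $A(t)+R=(L+A(t))-J$ is upper triangular, with diagonal
entries $kh-\lambda_k=s_k$. Hence
\[
h\tr\mathsf w(J,A(t)+R)=h\sum_{k=0}^N\mathsf w(\lambda_k,s_k).
\]
We now change $\mathsf w(J,A(t)+R)$ into $\mathsf w(L,A(t))$ one letter at a
time. The operators $L$, $J$, $R$ have norm at most $2b$, and
$h\dim\K\le2b$. By Proposition~\ref{prop:bounded}, every letter therefore has
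$\|\cdot\|_{(q)}$-norm at most $C_qb^{1+1/q}$. For $r\ge2$, H\"older's
inequality with $q=2r-2$ bounds the total change of $h\tr$ by
$C_rb^{r-1/2}\|R\|_{(2)}$. For $r=1$, the same bound follows from the
Cauchy-Schwarz inequality. Together with \eqref{eq:R} and \eqref{eq:energy},
this proves \eqref{eq:complex}.

A general element of $\G_N$ is a limit of potentials whose first $N$ gaps are
open. Along such a sequence the eigenvalues converge, and $G(t)$ and
$H(u(t))$ converge pointwise and boundedly on $\R$. Their Poisson integrals
converge as well, so the theorem holds for the limit.
\end{proof}

\section{Approximation by rational data}\label{sec:approx}

In this section, $U$ is a real $\ell$-periodic function, where $\ell\ge1$ is
an integer, and $u$ is the solution with datum $u_0=U'$. Constants may depend
on bounds for the norms $\|U\|_{C^j}$, $j\ge0$. A Littlewood-Paley
decomposition gives
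\begin{equation}\label{eq:PiU}
\|\partial_x^j\Pi U\|_\infty\le C_j\quad(j\ge1),\qquad
|\Pi U(x-y)-\Pi U(x)|\le C\log(2+|y|).
\end{equation}
Fix $\chi\in C_c^\infty(-1,1)$ equal to $1$ near $0$. For a large
$\kappa\in2\pi\mathbb N$, set $N:=\kappa/h\in\mathbb N$ and
\begin{equation}\label{eq:Q}
\Psi:=\ee^{-\ii\Pi U},\qquad
Q:=\chi(D/\kappa)\Psi=\int_\R\kappa\check\chi(\kappa y)\Psi(\cdot-y)\dd y .
\end{equation}
Then $-D\Psi/\Psi=\Pi u_0$, and $Q$ is a polynomial in $z$ of degree at most
$N$. By \eqref{eq:PiU}, the ratio $\Psi(x-y)/\Psi(x)$ and all its derivatives
grow at most polynomially in $y$. The Schwartz function $\check\chi$ has
integral $1$, and its higher moments vanish. Taylor's formula therefore gives
\[
\|Q/\Psi-1\|_{C^j}\le C_{j,m}\kappa^{-m}\qquad\text{for all }j,m .
\]
By Rouch\'e's theorem, $Q$ has no zeros in the closed unit disc once $\kappa$
exceeds a constant. So $\Pi v_0:=-DQ/Q$ defines a potential $v_0\in\G_N$,
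with
\begin{equation}\label{eq:close}
\|v_0-u_0\|_{C^j}\le C_{j,m}\kappa^{-m}.
\end{equation}
Let $v=v^\kappa$ be the solution with datum $v_0$. Since
$s_0(v_0)\le\|v_0\|_\infty\le C$, Lemma~\ref{lem:bounds} applies to $v(t)$
with $b\le C\kappa$, for all $t$.

\begin{lemma}\label{lem:stability}
For all $m$, $p$, $n$, and $t$,
\begin{gather}
\|u(t)-v^\kappa(t)\|_\infty\le C_m(1+|t|)\kappa^{-m},\label{eq:stab}\\
|\Mom_p(u(t))-\Mom_p(v^\kappa(t))|+|I_p(u_0)-I_p(v_0)|
\le C_{m,p}(1+|t|)^{p+1}\kappa^{-m},\label{eq:stabM}\\
0\le s_n(u_0)\le C_m(1+nh)^{-m}.\label{eq:decay}
\end{gather}
\end{lemma}

\begin{proof}
Let $v=v^\kappa$, $\tilde v=v^{2\kappa}$, and
$\delta:=\|v_0-\tilde v_0\|_\infty$. Take $|\zeta|=\ee^{-h\eta}$ with
$\eta>0$. By \eqref{eq:Gerard},
\[
g:=\Omega_t^*k_\zeta
=(1-|\zeta|^2)^{1/2}\big(1-\bar\zeta\,\Omega_t^*S\Omega_t\big)^{-1}1,
\]
and we define $\tilde g$ likewise from $\tilde v$. The two isometries
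$\Omega_t^*S\Omega_t$ differ by at most $2h|t|\delta$ in norm, and
$|\zeta|/(1-|\zeta|)\le1/(h\eta)$. The resolvent identity gives
$\|g-\tilde g\|\le2|t|\delta/\eta$. Also,
\[
\|L_{v_0}g\|=\|L_{v(t)}k_\zeta\|\le C(\eta^{-1}+\kappa),
\]
and the same bound holds for $L_{\tilde v_0}\tilde g$. Now
\eqref{eq:kernel} yields
\[
\big|v(t)[\zeta]-\tilde v(t)[\zeta]\big|
=\big|\langle L_{v_0}g|g\rangle-\langle L_{\tilde v_0}\tilde g|\tilde g\rangle\big|
\le\delta+C|t|\delta\,\eta^{-1}(\eta^{-1}+\kappa).
\]
The harmonic extension on this circle is $\ee^{-\eta|D|}v(t)$. By
Lemma~\ref{lem:bounds}, it differs from $v(t)$ by at most $C\eta\kappa^2$,
and similarly for $\tilde v$. Take $\eta=\kappa^{-m-2}$ and use
\eqref{eq:close} with a sufficiently large exponent. We obtain
$\|v(t)-\tilde v(t)\|_\infty\le C_m(1+|t|)\kappa^{-m}$. The periodic flow is
continuous in Sobolev spaces, so $v^{2^j\kappa}(t)\to u(t)$ as $j\to\infty$.
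Summing over $j$ gives \eqref{eq:stab}.

The bound for $\Mom_p$ follows from \eqref{eq:stab}, the Riesz theorem, and
Lemma~\ref{lem:bounds}. By the min-max principle,
$|s_n(u_0)-s_n(v_0)|\le C_m\kappa^{-m}$, while $s_n(v_0)=0$ for
$nh\ge\kappa$. Letting $\kappa$ vary gives \eqref{eq:decay}, and the bound
for $I_p$ follows.
\end{proof}

\section{Growth of the critical norm for random data}\label{sec:critical}

We now take $U=U_0^\ell$. Constants depend only on the support and the bounds
in Definition~\ref{def:data}. The trivial estimate
$H\le h^{-1}\|\Pi v_0\|^2$ grows with the period. The next result replaces it
by one that is uniform in the period and sublinear in time.

\begin{proposition}\label{prop:critical}
For all $t\in\R$, $\;\E\,H(v^\kappa(t))\le C(1+\kappa^2|t|)^{2/3}$.
\end{proposition}

The idea is that changing one $\xi_j$ perturbs the pair $(L,M)$ very little,
once the spaces $\K$ are suitably identified. Long waves of $v(t)$ then
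depend weakly on each variable, so they have small variance.

\begin{proof}
\emph{Variation of the phase.} Replace one of the $\ell$ variables $\xi_j$ by
an independent copy, and join the two data by the segment $U+s\xi$,
$0\le s\le1$. Here $\xi$ is the periodization of a function with bounded
support and bounded derivatives. A dot denotes $\partial_s$. Up to a
constant, $\varphi=\kappa x-2\operatorname{Im}\log Q$. By \eqref{eq:Q},
$\dot\varphi$ differs by a constant from
\[
f(x):=\xi(x)+2\operatorname{Re}\int_\R\kappa\check\chi(\kappa y)
\big(\Pi\xi(x-y)-\Pi\xi(x)\big)\frac{\Psi(x-y)}{Q(x)}\dd y ,
\]
and $\dot v_0=f'$. For $i\ge1$, $\partial_x^i\Pi\xi$ is the periodization of
a function that is $O((1+x^2)^{-1})$ after translation. With \eqref{eq:PiU},
this gives
\begin{equation}\label{eq:f}
\int_0^\ell\big(|f|+|f'|+|f|^2\big)\dd x\le C .
\end{equation}

\emph{Variation of the operators.} Let $P=P_{v_0}$. We have
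$1-P=T_{z\Theta}T_{\overline{z\Theta}}$, and differentiating gives
$\dot P=\ii[T_f,P]$. We may therefore identify the spaces $\K$ along the
segment by means of the unitary flow generated by $\ii T_f$. In this moving
frame,
\[
\dot M=-\ii P[T_f,S]P=-\ii\,\langle S\,\cdot\,|f\rangle\,1,\qquad
\dot L=-PT_{f'}P-\ii\,[PT_fP,L].
\]
Let $\|\cdot\|_{S_1}$ be the trace norm. By Lemmas~\ref{lem:model}(ii) and
\ref{lem:bounds},
\[
\|PT_FP\|_{S_1}\le\tr(PT_{|F|}P)\le C\kappa\int_0^\ell|F|\dd x .
\]
Since $\|L|_\K\|\le C\kappa$, \eqref{eq:f} gives
$\|\dot L\|_{S_1}\le C\kappa^2$. For real $t$ and $E=\ee^{-2\ii htL}$,
Duhamel's formula then gives $\|\dot E\|_{S_1}\le Ch|t|\kappa^2$.

\emph{Variation of the Fourier coefficients.} By Lemma~\ref{lem:model}(ii)
and \eqref{eq:V},
$\overline{\widehat v_k(t)}=\ee^{-\ii kh^2t}\,h\tr(ME)^k$. Hence
\[
|\partial_s\widehat v_k(t)|
\le hk\,\big|\langle SE(ME)^{k-1}1|f\rangle\big|+hk\,\|\dot E\|_{S_1}.
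\]
We have $(ME)^{k-1}1=P(S\ee^{-2\ii htL_{v_0}})^{k-1}1$. By
\eqref{eq:Gerard}, the vectors $(S\ee^{-2\ii htL_{v_0}})^{k-1}1$ are
orthonormal. By Bessel's inequality, the squares of the inner products above
sum to at most $\langle f^2\rangle\le Ch$. Thus, for $0<\rho\le1$,
\[
\sum_{0<hk\le\rho}|\partial_s\widehat v_k(t)|^2
\le Ch\big(\rho^2+\kappa^4t^2\rho^3\big).
\]

\emph{Conclusion.} The law of $v(t)$ is invariant under integer translations,
so $\E\,\widehat v_k(t)=0$ for $0<hk<2\pi$. The Efron-Stein inequality
\cite[Theorem 3.1]{BLM} bounds the variance of a function of independent
variables by half the sum of its mean squared changes when one variable is
resampled. There are $\ell=2\pi/h$ variables, so
\[
\E\sum_{0<hk\le\rho}|\widehat v_k(t)|^2\le C\big(\rho^2+\kappa^4t^2\rho^3\big).
\]
Apply this on dyadic blocks for $hk\le\rho$, and use the conservation of the
$L^2$ norm for $hk>\rho$. We get
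\[
\E\,H(v(t))\le C\big(1+\kappa^4t^2\rho^2+\rho^{-1}\big).
\]
It remains to choose $\rho=(1+\kappa^2|t|)^{-2/3}$.
\end{proof}

\section{Long-time asymptotics}\label{sec:long-time}

\subsection{Uniform relaxation on circles}

\begin{proof}[Proof of Theorem~\ref{thm:circle}]
Apply Theorem~\ref{thm:complex} to $v=v^\kappa$ and the word $A^p$. It shows
that $G(t)=\Mom_p(v(t))$ has a bounded holomorphic extension to the lower
half-plane. By Lemma~\ref{lem:bounds} and the Poisson formula,
$|G|\le C\kappa^{p+1}$ there. For $1\le\theta\le T$, Cauchy's theorem on a
rectangle gives
\[
\left|\frac1T\int_0^TG(\tau)\dd\tau-\frac1T\int_0^TG(\tau-\ii\theta)\dd\tau\right|
\le C\kappa^{p+1}\frac\theta T .
\]
By Proposition~\ref{prop:critical},
$\E\,\widetilde H(\tau-\ii\theta)\le C\kappa^{4/3}T^{2/3}$ for
$0\le\tau\le T$. So \eqref{eq:complex} and Jensen's inequality yield
\[
\E\,|G(\tau-\ii\theta)-I_p(v_0)|
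\le C\kappa^{p+1}\big(T^{2/3}/\theta\big)^{1/4}.
\]
With $\theta=T^{14/15}$, both errors are at most $C\kappa^{p+1}T^{-1/15}$.
Choose $\kappa$ so that $\kappa^{p+1}$ is comparable to $T^{1/240}$. The
errors are then $O(T^{-1/16})$. Finally, \eqref{eq:stabM} with $m$ large
allows us to replace $v$ by $u^\ell$ at a cost $O(T^{-1})$.
\end{proof}

\subsection{The infinite-volume limit}

We use \cite[Theorems 1.1 and 1.2]{Wang}. For every real datum in
$C_b^\infty(\R)$, the equation \eqref{eq:BO} has a unique solution in
$C^\infty(\R;C_b^\infty(\R))$. On bounded time intervals, the flow maps
bounded subsets of $C_b^\infty$ to bounded subsets, and on such subsets it is
continuous for the topology of $C^\infty_{\mathrm{loc}}$. Since
$u_0^\ell=u_0$ on intervals that exhaust $\R$, it follows that
$u^\ell(t)\to u(t)$ locally uniformly and boundedly, with all derivatives.

The operator $\Pi_\eta:=(1-\ee^{-\eta|D|})\Pi$ is a convolution whose kernel
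has a principal value singularity at the origin and is $O(x^{-2})$ at
infinity. It therefore acts on $C_b^\infty$. Below, $\mathcal L^q$ denotes
the space with norm $\av{|F|^q}^{1/q}$.

\begin{lemma}\label{lem:limit}
The limit $\Pi u(t):=\lim_{\eta\to\infty}\Pi_\eta u(t)$ exists in
$\mathcal L^2$. For every $q<\infty$, $\Pi u^\ell(t)\to\Pi u(t)$ in
$\mathcal L^q$ as $\ell\to\infty$, with bounds that are locally uniform in
$t$. Moreover, $|D|u^\ell(t)\to|D|u(t)$ pointwise and boundedly.
\end{lemma}

\begin{proof}
By translation invariance, $\av{F}=\E\langle F\rangle$ for the periodic
fields under consideration. Using $\ee^{-2\eta\xi}\le(\eta\xi)^{-1}$ and
\eqref{eq:stab}, we get
\[
\av{|\Pi u^\ell(t)-\Pi_\eta u^\ell(t)|^2}
\le\frac2\eta\,\E\,H(v^\kappa(t))+C(1+|t|)^2\kappa^{-2}.
\]
Take $\kappa$ comparable to $\eta^{1/2}$. By
Proposition~\ref{prop:critical}, the right-hand side tends to zero as
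$\eta\to\infty$, uniformly in $\ell$. For fixed $\eta$, dominated convergence
gives $\Pi_\eta u^\ell(t)\to\Pi_\eta u(t)$ pointwise and boundedly. The same
argument applies to $|D|$, whose kernel is also $O(x^{-2})$. This proves the
statements in $\mathcal L^2$. By the Riesz theorem, $\Pi u^\ell(t)$ is
bounded in every $\mathcal L^q$ with $q<\infty$, and interpolation completes
the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:line}]
By \eqref{eq:decay} and Helly's theorem, all the functions $\sigma_\ell$ lie
in a fixed compact subset of $L^1(0,\infty)$. Their laws therefore have limit
points. We first show that each limit point is deterministic.

Let $a$ be larger than $1$ plus the uniform bound on $\|u_0^\ell\|_\infty$,
and consider
\[
X_\ell(a):=h\sum_{n\ge0}\Big(\frac1{\lambda_n+a}-\frac1{nh+a}\Big)
=\int_0^\infty\Big(\frac1{k-\sigma_\ell(k)+a}-\frac1{k+a}\Big)\dd k+O(h).
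\]
Resampling one $\xi_j$ changes $u_0^\ell$ by a function $w$ with
$\int_0^\ell|w|\dd x\le C$. Before and after this change, the Lax operator
$L$ satisfies $\|(D+a)(L+a)^{-1}\|\le C$. So the square of the
Hilbert-Schmidt norm of $|w|^{1/2}(L+a)^{-1}$ is at most
\[
C\,\langle|w|\rangle\sum_{n\ge0}(nh+a)^{-2}\le C .
\]
By the resolvent identity, $(L+a)^{-1}$ changes by $O(1)$ in trace norm. By
Lidskii's inequality, $X_\ell(a)$ changes by $O(h)$. The Efron-Stein
inequality gives $\operatorname{Var}X_\ell(a)=O(h)$. The limits of these
Stieltjes transforms determine the increasing function $k-\sigma(k)$. Hence
every limit point of the laws is concentrated on a single function $\sigma$.

Along the corresponding subsequence,
$\E\,I_p(u_0^\ell)=\E\int\sigma_\ell^p\dd k\to\int\sigma^p\dd k$. By
Lemma~\ref{lem:limit},
\[
\E\,\frac1T\int_0^T\Mom_p(u^\ell(t))\dd t\longrightarrow
\frac1T\int_0^T\av{(\Pi u(t))^p\,\overline{\Pi u(t)}}\dd t .
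\]
Theorem~\ref{thm:circle} now gives \eqref{eq:main} for this $\sigma$ and for
every $T\ge1$. Letting $T\to\infty$ shows that the numbers
$\int\sigma^p\dd k$, $p\ge1$, do not depend on the subsequence. These numbers
determine a bounded, nonnegative, nonincreasing function. The limit point is
therefore unique, and $\sigma_\ell\to\sigma$ in probability.
\end{proof}

\end{document}
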